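\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\SL}{\mathrm{SL}(2,\R)}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title[The transition to Cantorval spectrum]{Quantitative almost reducibility of almost Mathieu cocycles and the transition to Cantorval spectrum}
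\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove quantitative almost reducibility for the non-critical almost Mathieu cocycle at every irrational frequency $\alpha$, and use it to locate two arithmetic phase transitions. Let $\lambda$ be the coupling and $\beta(\alpha)$ the exponential rate of rational approximation of $\alpha$. In every dimension $d\ge2$, the spectrum of the separable almost Mathieu operator is a finite union of intervals if $|\ln\lambda|>2\beta(\alpha)$, and a Cantorval if $0<|\ln\lambda|<2\beta(\alpha)$. This answers a question of Helffer, Liu, Qu and Zhou. In dimension one, the same line separates $\frac12$-H\"older from non-H\"older integrated density of states, and homogeneous from non-homogeneous spectrum. The transition for the Parreau--Widom condition is at $|\ln\lambda|=\beta(\alpha)$.
\end{abstract}
\maketitle

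\section{Introduction}
The almost Mathieu operator on $\ell^2(\Z^d)$ is
\begin{equation}\label{op}
H=\Delta+\sum_{j=1}^d2\lambda_j\cos2\pi(\theta_j+n_j\alpha_j)\,\delta_{nn'},
\end{equation}
with nearest neighbor hopping $\Delta$, \emph{couplings} $\lambda_j>0$, irrational \emph{frequencies} $\alpha_j$ and \emph{phases} $\theta_j$. For $d=1$ we denote its spectrum by $\Sigma=\Sigma_{\lambda,\alpha}$, its integrated density of states (IDS) by $N$ and its Lyapunov exponent by $L$. For general $d$ the spectrum is the sum $\Sigma_{\lambda_1,\alpha_1}+\dots+\Sigma_{\lambda_d,\alpha_d}$. Let $p_n/q_n$ be the convergents of $\alpha$, and put
\[
\beta=\beta(\alpha)=\limsup_{n\to\infty}\frac{\ln q_{n+1}}{q_n}\in[0,\infty],\qquad \ell=|\ln\lambda|.
\]
For $d=1$ and $\lambda>1$, the almost sure spectral type changes at $\ell=\beta$ \cite{AYZ}. Our subject is how the competition between $\ell$ and $\beta$ shapes the spectrum as a set. The main goal is Theorem \ref{thmD}, which gives its topological type for $d\ge2$.

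\subsection{Almost reducibility and the heights of spectral gaps}
A \emph{gap} of a compact set $K\subset\R$ is a component of $\R\setminus K$, bounded or not. By the gap labelling theorem \cite{JM,DF}, each gap of $\Sigma$ has a \emph{label} $k\in\Z$, with $N\equiv-k\alpha \bmod 1$ on the gap. The two unbounded gaps have label $0$.

Almost reducibility, which goes back to Eliasson \cite{E}, bounds the length of a gap in terms of its label. For Diophantine $\alpha$, Leguil--You--Zhao--Zhou \cite{LYZZ} obtained exponential decay at every rate $r<\ell$. Liu--Shi \cite{LiuShi} obtained exponential decay for finite $\beta$ and weak coupling. Li \cite{Li} treated small Gevrey potentials, by conjugating away all non-resonant Fourier modes at once and estimating the gap from the resonant mode that remains.

We apply this idea to a different quantity. For $k\ne0$, the \emph{height} $h_k$ is the maximum of $L-\max(0,\ln\lambda)$ on the gap with label $k$, and $h_k=0$ if there is no such gap. Since the Lyapunov exponent is a conjugacy invariant, the size of the conjugacy does not enter the estimate. The result needs no arithmetic condition.

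\begin{theorem}\label{thmA}
Let $\alpha$ be irrational, $\lambda\ne1$ and $0<r<\ell$. For all large $n$ and all $|k|\ge q_n/2$,
\begin{equation}\label{heights}
h_k\le e^{-rq_n/2}\qquad\text{and}\qquad h_k\cdot\min_{|j|\le4q_n}\|(k-j)\alpha\|_\T\le e^{-rq_n},
\end{equation}
where $\|\cdot\|_\T$ is the distance to $\Z$.
\end{theorem}

\subsection{H\"older continuity and homogeneous spectrum}
The set $\Sigma$ is \emph{homogeneous} if $|\Sigma\cap(E-t,E+t)|\ge ct$ for some $c>0$, all $E\in\Sigma$ and all $0<t\le1$. Let $\lambda\neq1$. The IDS is $\frac12$-H\"older for Diophantine $\alpha$ by Avila--Jitomirskaya \cite{AJ}, and for $\beta=0$ by Avila \cite{A1}. Homogeneity for $\beta=0$ was proved in \cite{LYZZ}, after work of Damanik--Goldstein--Schlag--Voda \cite{DGSV}. For $\beta>0$, H\"older continuity \cite{LiuYuan,HZ} and homogeneity \cite{LiuShi} are known when $\ell$ is large enough in terms of $\beta$. In the other direction, Avila--Last--Shamis--Zhou \cite{ALSZ} showed that both properties fail for frequencies that are sufficiently well approximated by rationals. To our knowledge the place where they break down was not known.

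\begin{theorem}\label{thmB}
Let $\alpha$ be irrational and $\lambda\ne1$.
\begin{enumerate}
\item[(i)] If $\ell>2\beta$, then $N$ is $\frac12$-H\"older continuous and $\Sigma$ is homogeneous.
\item[(ii)] If $\ell<2\beta$, then at every endpoint of every gap, $N$ satisfies no H\"older condition and $\Sigma$ has lower Lebesgue density zero. In particular $\Sigma$ is not homogeneous.
\end{enumerate}
\end{theorem}

\subsection{The Parreau--Widom condition}
The heights are the critical values of the Green function of $\C\setminus\Sigma$, so the \emph{Parreau--Widom condition} reads $\sum_kh_k<\infty$. It is weaker than homogeneity, and is a basic hypothesis in inverse spectral theory. It was shown in \cite{ALSZ} that it too fails for well approximated frequencies. Its threshold turns out to be different.

\begin{theorem}\label{thmC}
Let $\alpha$ be irrational and $\lambda\neq1$. Then $\sum_kh_k<\infty$ if $\ell>\beta$, and $\sum_kh_k=\infty$ if $\ell<\beta$.
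\end{theorem}

\subsection{Cantorval spectrum}
A sum of Cantor sets can be a Cantor set, a finite union of intervals, or something in between \cite{MeO}. A nonempty compact set $K\subset\R$ is a \emph{Cantorval} if it is the closure of its interior and no nondegenerate interval contained in $K$ shares an endpoint with a gap. Such a set has infinitely many gaps and uncountably many components, none of them isolated. Damanik--Fillman--Gorodetski \cite{DFG} asked about this structure for separable operators of Fibonacci type.

For \eqref{op} with $d\ge2$, Takase \cite{T} used the Newhouse Gap Lemma to show that the spectrum is an interval when the frequencies are Diophantine and the couplings are small. Li \cite{Li} extended this to Gevrey potentials. At the critical coupling, Helffer--Liu--Qu--Zhou \cite{HLQZ} found frequencies for which the spectrum is a Cantor set. They asked whether there is $\lambda_*$ such that the spectrum is an interval for $\lambda<\lambda_*$ and a Cantorval for $\lambda_*<\lambda<1$.

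\begin{theorem}\label{thmD}
Let $d\ge2$, and let $K$ be the spectrum of \eqref{op}.
\begin{enumerate}
\item[(i)] If $|\ln\lambda_j|>2\beta(\alpha_j)$ for at least two indices $j$, then $K$ is a finite union of intervals.
\item[(ii)] If $\alpha_1=\dots=\alpha_d=\alpha$ and $0<|\ln\lambda_j|<2\beta(\alpha)$ for all $j$, then $K$ is a Cantorval.
\item[(iii)] For $(\alpha_1,\dots,\alpha_d)$ in a dense $G_\delta$ subset of $\R^d$, $K$ is a Cantorval whenever all $\lambda_j\ne1$.
\end{enumerate}
\end{theorem}

Thus for almost every frequency vector there is no Cantorval phase: the spectrum has finitely many gaps at all non-critical couplings. For equal frequencies with $\beta>0$ there is such a phase, and it begins at $\lambda_*=e^{-2\beta}$.

\begin{remark}
In (i) the finite union need not be a single interval. The spectrum is continuous in the frequency for the Hausdorff metric \cite{AMS}. Hence, for fixed non-critical couplings, (ii) gives any prescribed minimal number of gaps for all $\alpha$ in an open dense set of irrationals. We do not treat the borderline cases $\ell=2\beta$ in Theorems \ref{thmB} and \ref{thmD}, or $\ell=\beta$ in Theorem \ref{thmC}.
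\end{remark}

\subsection{Structure of the paper}
Section 2 collects notation and known results. Section 3 contains the elimination of non-resonant modes, and Section 4 the almost reducibility statements. Theorems \ref{thmA}--\ref{thmD} are proved in Sections 5--8. An interpolation lemma is proved in the Appendix.

\section{Preliminaries}
By Aubry duality, $\Sigma_{\lambda,\alpha}=\lambda\Sigma_{1/\lambda,\alpha}$, and this dilation preserves the IDS and the heights. So from now on $0<\lambda<1$ and $\lambda=e^{-\ell}$. We write $e(x)=e^{2\pi ix}$.

\subsection{Scales and norms}
For $n\ge1$,
\begin{equation}\label{cf}
\frac1{2q_{n+1}}<|q_n\alpha-p_n|<\frac1{q_{n+1}},
\end{equation}
\begin{equation}\label{sep}
\|m\alpha\|_\T>\frac1{2q_n}\quad\text{and}\quad|e(m\alpha)-1|>\frac2{q_n}\qquad\text{for }0<|m|<q_n.
\end{equation}

\begin{lemma}\label{interp}
For each integer $M\ge1$ there is $C$ with the following property. Let $q=q_n\ge2$, $x\in\R$ and $z_j=e(x+j\alpha)$. Every polynomial $P$ of degree less than $Mq$ satisfies
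\[
\max_{|z|=1}|P(z)|\le q^C\max_{0\le j<q,\ 0\le p<M}|P^{(p)}(z_j)|.
\]
\end{lemma}

The \emph{strip $r$} is $\{|\Im\theta|\le r/2\pi\}$, and $\|f\|_r$ is the supremum norm on it. For $1$-periodic $f$ we also use the Banach algebra norm $|f|_r=\sum_m\|\hat f(m)\|e^{r|m|}$. Matrices carry the operator norm.

Many statements below concern sequences indexed by $n$ in an infinite subset of $\mathbb N$. We then write $q=q_n$ and drop the index elsewhere. A sequence is \emph{tame} if it is $O(e^{cq})$ for every $c>0$, and \emph{negligible} if it is $O(e^{-cq})$ for some $c>0$. For functions these words refer to the supremum on the strip in use, and $f\approx g$ means that $f-g$ is negligible. The product of a tame and a negligible sequence is negligible. If a sequence of numbers is not negligible, its reciprocal is tame along a subsequence.

\subsection{Cocycles and conjugacies}
For a $1$-periodic $A:\R\to\SL$, let $A^{(m)}(\theta)=A(\theta+(m-1)\alpha)\cdots A(\theta)$. We write $L(A)$ for the Lyapunov exponent and, if $A$ is homotopic to a constant, $\rho(A)$ for the fibered rotation number. The rotation by the angle $2\pi\xi$ is $R_\xi$.

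A \emph{conjugacy} is an analytic $B:\R\to\SL$ with $B(\theta+1)=\pm B(\theta)$. Its degree is the number of half turns of its first column over $[0,1]$. The cocycle $A^B(\theta)=B(\theta+\alpha)^{-1}A(\theta)B(\theta)$ has the same Lyapunov exponent as $A$. We use the standard relations
\begin{equation}\label{rot}
2\rho(A^B)\equiv2\rho(A)-\alpha\deg B \bmod 1,\qquad \|2\rho(A)-2\xi\|_\T\le C\|A-R_\xi\|_0 .
\end{equation}
If all $A(\theta)$ preserve a fixed double cone, then $2\rho(A)\equiv0$. Moreover,
\begin{equation}\label{deg}
|\deg B|\le C_r(1+\ln\|B\|_r)\qquad(r>0).
\end{equation}
Indeed, $\deg B$ is the winding number of $(B_{11}+iB_{21})^2$. This function has modulus at least $\|B\|_0^{-2}$ on $\R$, so truncating its Fourier series at order $C_r(1+\ln\|B\|_r)$ does not change the winding number.

\subsection{The almost Mathieu cocycle and its dual}
Put
\[
A_E(\theta)=\mat{E-2\lambda\cos2\pi\theta}{-1}10,\qquad L(E)=L(A_E),\qquad\rho(E)=\rho(A_E).
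\]
Then $N=1-2\rho$, so $2\rho\equiv k\alpha$ on the closure of the gap with label $k$. The dual operator
\[
(\hat H_xu)(m)=\lambda u(m+1)+\lambda u(m-1)+2\cos2\pi(x+m\alpha)\,u(m)
\]
also has spectrum $\Sigma$. Let $D_m(x)$ be the determinant of $\hat H_x-E$ restricted to $[0,m-1]$, with $D_0=1$. It is a trigonometric polynomial of degree $m$ whose top coefficient has modulus one. We use the following known facts; see \cite{DF} for general background.

\begin{enumerate}
\item[(F1)] $L(z)=\int\ln|z-E|\,dN(E)$ for $z\in\C$. This function is continuous and vanishes exactly on $\Sigma$ \cite{BJ}. So it is the Green function of $\C\setminus\Sigma$, the set $\Sigma$ has capacity $1$, and $dN$ is its equilibrium measure. Also $L$ is concave on each gap.
\item[(F2)] $dN$ has support $\Sigma$ and is absolutely continuous \cite{AD}.
\item[(F3)] For every $c>0$ there is $C$ such that $\|A_E^{(m)}\|_\ell\le Ce^{cm}$ and $|D_m(x)|\le Ce^{cm}$ for all $E\in\Sigma$, $x\in\R$ and $m\ge0$. Indeed, for $E\in\Sigma$ the exponent of $A_E(\cdot+iy)$ vanishes when $|2\pi y|\le\ell$, and the dual exponent equals $\ell$ \cite[Appendix A]{A2}. Uniformity follows from unique ergodicity and compactness.
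\item[(F4)] For $E\in\Sigma$ there are $x\in\R$ and a solution of $\hat H_xu=Eu$ with $u(0)=1$ and $\sup|u|=1$ \cite{AJ}.
\item[(F5)] $L(E)\ge c\min(1,\dist(E,\Sigma))$, by the Combes--Thomas estimate.
\end{enumerate}

\subsection{Thickness}
Let $G$ be a bounded gap of a compact set $K$. The \emph{bridge} at an endpoint of $G$ runs from that endpoint, away from $G$, to the first gap of length at least $|G|$. The \emph{thickness} of $K$ is the infimum of the ratios $|\text{bridge}|/|G|$.

\begin{theorem}[Gap Lemma \cite{N,Ast}]\label{gaplemma}
Let $K_1,K_2\subset\R$ be compact sets of thickness greater than $1$. If every bounded gap of either set is shorter than the diameter of the other, then $K_1+K_2$ is an interval.
\end{theorem}

\section{The (non-)resonant modes}
Fix $q=q_n$ and $\xi\in\R$. In the unitary coordinates $(v_1\pm iv_2)/\sqrt2$ we have $R_\xi=\operatorname{diag}(e(\xi),e(-\xi))$, and an $\mathrm{sl}(2,\R)$-valued function has the form
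\[
f=\mat{if_{\rm d}}{f_{\rm o}}{\overline{f_{\rm o}}}{-if_{\rm d}},\qquad f_{\rm d}\text{ real}.
\]
A Fourier mode $m$ of $f_{\rm d}$ is \emph{resonant} if $|e(m\alpha)-1|<1/q$. A mode $m$ of $f_{\rm o}$ is \emph{resonant} if $|e(m\alpha-2\xi)-1|<1/q$. By \eqref{sep},
\begin{equation}\label{apart}
\text{distinct resonant modes of the same entry differ by at least }q.
\end{equation}
The next lemma comes from Hou--You \cite{HY}; see \cite{CCYZ,Li} for cocycles. We include the short proof.

\begin{lemma}\label{elim}
There are absolute constants $c,C>0$ with the following property. If $|f|_r\le cq^{-2}$, then there are $\mathrm{sl}(2,\R)$-valued $Y$ and $g$ such that $g$ has only resonant modes and
\[
e^{-Y(\theta+\alpha)}R_\xi e^{f(\theta)}e^{Y(\theta)}=R_\xi e^{g(\theta)},\qquad |Y|_r\le Cq|f|_r,\quad|g|_r\le C|f|_r.
\]
\end{lemma}

\begin{proof}
Let $\mathbb P$ be the projection on the non-resonant modes, and $\mathcal TY=R_\xi^{-1}Y(\cdot+\alpha)R_\xi-Y$. The operator $\mathcal T$ multiplies the modes of $Y_{\rm d}$ by $e(m\alpha)-1$ and those of $Y_{\rm o}$ by $e(m\alpha-2\xi)-1$. So it has an inverse of norm $O(q)$ on the range of $\mathbb P$. Write
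\[
e^{-Y-\mathcal TY}e^fe^Y=\exp\big(f-\mathcal TY+\mathcal Q(Y)\big).
\]
For $|f|_r,|Y|_r\le s\ll1$, the map $\mathcal Q$ has size $O(s^2)$ and Lipschitz constant $O(s)$. Hence $Y\mapsto\mathcal T^{-1}\mathbb P(f+\mathcal Q(Y))$ is a contraction of the ball $|Y|_r\le Cq|f|_r$ in the range of $\mathbb P$, if $c$ is small. Take its fixed point and $g=(1-\mathbb P)(f+\mathcal Q(Y))$.
\end{proof}

\section{Quantitative almost reducibility}
We do not iterate over scales. At each scale $q$, duality brings the cocycle exponentially close to a rotation, with no control on the rate. One application of Lemma \ref{elim} then gives the sharp rate.

\subsection{The initial conjugacy}
Interpolating the dual determinant along an orbit is an idea of Jitomirskaya \cite{J}. Here we interpolate derivatives too, which removes the need to discuss resonances of the phase. The passage from a Bloch wave to a conjugacy follows Avila--Jitomirskaya \cite{AJ} and Avila \cite{A1}.

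\begin{lemma}\label{bloch}
Let $E=E_n\in\Sigma$. Along a subsequence there are numbers $\zeta$ of modulus one and $\C^2$-valued trigonometric polynomials $U$ such that, on every strip $r<\ell$, both $U$ and $1/\|U(\cdot)\|$ are tame and
\begin{equation}\label{blocheq}
A_E(\theta)U(\theta)\approx\zeta U(\theta+\alpha).
\end{equation}
\end{lemma}

\begin{proof}
Take $x$ and $u$ from (F4). The function $e(3qy)D_{3q}(y)$ is a polynomial of degree $6q$ in $e(y)$, with maximum at least $1$ on the unit circle. By Lemma \ref{interp} with $M=7$, there is $j\in[q,2q)$ such that the Taylor coefficients of $P(t)=D_{3q}(x-j\alpha+t)=\sum_pP_pt^p$ satisfy
\begin{equation}\label{Plarge}
\max_{p\le6}|P_p|\ge q^{-C}.
\end{equation}
Now $P(t)$ is the determinant of $\hat H_{x+t}-E$ restricted to $W=[-j,3q-1-j]\supset[-q,q]$. Let $F(t)$ be the column with index $0$ of the adjugate of this matrix, extended by zero to $\Z$. Then
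\[
(\hat H_{x+t}-E)F(t)=P(t)\delta_0+Z(t),
\]
where $Z(t)$ is supported on the two sites adjacent to $W$.

For sequences write $|F|_r=\sum_m|F(m)|e^{r|m|}$. The entry $F(t)(m)$ is $(-\lambda)^{|m|}$ times a product of two determinants on subintervals of $W$. It is a trigonometric polynomial in $t$ of degree at most $3q$. By (F3) and Bernstein's inequality, for $p\le6$ the Taylor coefficient $F_p$ is tame in $|\cdot|_\ell$, and $Z_p$ is negligible in $|\cdot|_r$ for every $r<\ell$. Comparing coefficients of $t^p$ gives
\begin{equation}\label{taylor}
(\hat H_x-E)F_p=P_p\delta_0+Z_p-\sum_{i=1}^pV_iF_{p-i},
\end{equation}
with uniformly bounded multiplication operators $V_i$. The pairing of the left side with $u$ is zero. Therefore, if $|F_i|_0$ is negligible for all $i<p$, then $P_p$ is negligible.

By \eqref{Plarge} there is a least $p\le5$ for which $|F_p|_0$ is not negligible. Pass to a subsequence on which $1/|F_p|_0$ is tame. For $i<p$ and $r<\ell$, the norm $|F_i|_r\le|F_i|_0^{1-r/\ell}|F_i|_\ell^{r/\ell}$ is negligible. So the right side of \eqref{taylor} is negligible in $|\cdot|_r$. Set
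\[
\psi(\theta)=\sum_mF_p(m)e(m\theta),\qquad\zeta=e(x),\qquad U(\theta)=\big(\zeta\psi(\theta),\psi(\theta-\alpha)\big)^T.
\]
Then $\zeta\psi(\theta+\alpha)+\bar\zeta\psi(\theta-\alpha)\approx(E-2\lambda\cos2\pi\theta)\psi(\theta)$, which is \eqref{blocheq}. Moreover $\|U\|_\ell$ and $1/\|U\|_0$ are tame.

Suppose that along some subsequence $U(\theta_0)$ is negligible, for points $\theta_0$ in a strip $r<\ell$. By \eqref{blocheq} and (F3), $U(\theta_0+i\alpha)$ is negligible uniformly in $0\le i<q$. The modes $|m|\ge q/2$ of $U$ are negligible on the strip $r$. So Lemma \ref{interp} with $M=1$ shows that $U=O(e^{-cq})$ on the line $\Im\theta=\Im\theta_0$, for some $c>0$. Hence
\[
\|\hat U(m)\|\le\min\big(Ce^{-cq+r|m|},\ \|U\|_\ell e^{-\ell|m|}\big),
\]
and $\|U\|_0$ is negligible. This contradiction shows that $1/\|U(\cdot)\|$ is tame.
\end{proof}

\begin{proposition}\label{start}
Let $E=E_n$ be real with $\dist(E,\Sigma)$ negligible, and let $0<r<\ell$ and $\delta>0$. Along a subsequence there are conjugacies $B$ with $\|B\|_r\le e^{\delta q}$ and $\deg B=o(q)$ such that $A_E^B=R_\xi e^f$, where $\xi\in\R$ and $|f|_r$ is negligible.
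\end{proposition}

\begin{proof}
We start on a strip between $r$ and $\ell$ and shrink it slightly a finite number of times. Apply Lemma \ref{bloch} at the point of $\Sigma$ nearest to $E$. Since $U$ is tame, \eqref{blocheq} also holds at $E$.

There is a tame, holomorphic, $1$-periodic $V$ with $\det(U,V)=1$. To see this, let $V_0=(-\overline{U_2},\overline{U_1})^T/\|U\|^2$. Since $\det(U,V_0)=1$, we have $\bar\partial V_0=gU$ with a smooth tame scalar $g$. The Cauchy transform on the annulus in the variable $e(\theta)$ gives a tame solution of $\bar\partial w=g$. Take $V=V_0-wU$.

We also note that if $\varphi$ is tame and $\varphi(\cdot+\alpha)\approx\chi\varphi$ with $|\chi|=1$, then on a smaller strip
\begin{equation}\label{onemode}
\varphi(\theta)\approx\hat\varphi(m)e(m\theta),
\end{equation}
where $m$ minimizes $|e(m\alpha)-\chi|$ over $|m|<q/2$. Indeed, the other divisors in this range exceed $1/q$ by \eqref{sep}, and the modes outside it are negligible.

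Write $U^*(\theta)=\overline{U(\bar\theta)}$, and let $\Re U$, $\Im U$ denote the analytic continuations of the real and imaginary parts. Then $A_EU^*\approx\bar\zeta U^*(\cdot+\alpha)$. By \eqref{onemode} with $\chi=1$, we have $\det(U,U^*)\approx d_0$ for a constant $d_0$.

\emph{Case 1: $d_0$ is not negligible.} Pass to a subsequence on which $1/d_0$ is tame. Let $W=(\Re U,\pm\Im U)$, with the sign that makes $\det W>0$ on $\R$. Then $\det W\approx|d_0|/2$, the conjugacy $B=W/\sqrt{\det W}$ is tame, and $A_E^B\approx R_\xi$ for some $\xi$.

\emph{Case 2: $d_0$ is negligible.} Put $\varphi=\det(U^*,V)$. Then $U^*=\varphi U+\det(U,U^*)V\approx\varphi U$. It follows that $|\varphi|\approx1$ on $\R$ and $\varphi(\cdot+\alpha)\approx\zeta^2\varphi$. By \eqref{onemode}, $\varphi\approx\kappa^2$ with $\kappa(\theta)=e(m\theta/2+\phi)$ and $\phi\in\R$. Here $e(m\alpha)\approx\zeta^2$, and $m=o(q)$ because $\varphi$ is tame. Therefore $(\kappa U)^*\approx\kappa U$, and the real vectors $\tilde U=\Re(\kappa U)$ and $\tilde V=\Re(V/\kappa)$ satisfy
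\[
A_E\tilde U\approx\pm\tilde U(\cdot+\alpha),\qquad\det(\tilde U,\tilde V)\approx1.
\]
So $B_0=(\tilde U,\tilde V/\det(\tilde U,\tilde V))$ is a tame conjugacy, and $A_E^{B_0}\approx\pm\smat1{b(\theta)}01$ with $b$ tame. Let $B=B_0\operatorname{diag}(e^{\delta'q},e^{-\delta'q})$. If $\delta'\in(0,\delta)$ is small enough, then $A_E^B\approx\pm I$.

In both cases $\deg B=o(q)$, by \eqref{deg} for the tame conjugacy. A last reduction of the strip makes $|f|_r$ negligible.
\end{proof}

\subsection{The KAM step}
\begin{proposition}\label{step}
Let $0<r<\ell$ and $\epsilon=e^{-rq/2}$. Let $E=E_n$ be real, with $\dist(E,\Sigma)$ negligible and $L(E)>\epsilon^2$. Along a subsequence there are integers $m_1,m$ with
\[
|m_1|<q,\qquad|m|<2q,\qquad L(E)\le e^{-r|m_1|},
\]
and a conjugacy of degree $m_1+o(q)$ from $A_E$ to a cocycle $A'$ of one of the following kinds.
\begin{enumerate}
\item[(a)] $2\rho(A')\equiv0$.
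\item[(b)] $A'=R_\chi e^{f_1+f_2}$, where $f_1,f_2$ are $\mathrm{sl}(2,\R)$-valued, $f_1$ has only the modes $\pm m$, and
\[
\|f_1\|_0+\|f_2\|_0=O(\epsilon),\qquad|\sin2\pi\chi|\,\|f_2\|_0=O(\epsilon^2).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
By Proposition \ref{start} and Lemma \ref{elim}, a conjugacy of degree $o(q)$ takes $A_E$ to $R_\xi e^g$, where $g$ has only resonant modes and $|g|_r\to0$. From now on $\theta$ is real. Let $m_1$ be a resonant mode of least modulus for the off-diagonal entry, and put
\[
\mu=e^{-r|m_1|},\qquad\nu=\min(\mu,\epsilon^2/\mu).
\]
Since $\|e^{g(\theta)}\|\le e^{|g_{\rm o}(\theta)|}$, we have $L(E)\le\mu$. Hence $|m_1|<q$ and $\epsilon^2\le\nu\le\sqrt{\mu\nu}\le\epsilon$.

By \eqref{apart}, up to an error $O(\epsilon^2)$, the entry $g_{\rm d}$ is constant and $g_{\rm o}$ consists of the mode $m_1$ and at most one more mode $m_2$, with $|m_2|<q$. As $|m_2|\ge\max(|m_1|,q-|m_1|)$, the coefficient of the latter is at most $\nu$. Put $m=m_2-m_1$, or $m=0$ if there is no second mode. Conjugating by $R_{m_1\theta/2}$ multiplies $g_{\rm o}$ by $e(-m_1\theta)$. We obtain a cocycle
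\[
A_0\big(I+f_1+O(\epsilon^2)\big),\qquad A_0\in\SL,\quad\|A_0\|\le1+\mu,\quad\|f_1\|_0=O(\nu),
\]
where $A_0$ is constant and $f_1$ is $\mathrm{sl}(2,\R)$-valued with modes $\pm m$.

After conjugating by a constant rotation, $A_0=\smat\tau ab\tau$ in real coordinates, with $|a|\ge|b|$. Here $|a+b|=\|A_0\|-\|A_0\|^{-1}\le2\mu$. Let
\[
s=\min\big(\sqrt{|a/b|},\,2\sqrt{\mu/\nu}\big)\ge1,
\]
with $|a/b|=\infty$ if $b=0$, and conjugate by $\operatorname{diag}(s^{1/2},s^{-1/2})$. Call the result $A'$. Its constant part is $A_0'=\smat\tau{a/s}{bs}\tau$, and the other terms grow by a factor at most $s$. So $\|A'-A_0'\|_0=O(s\nu)=O(\epsilon)$.

If $s<\sqrt{|a/b|}$, then $|a|\ge4|b|$, so $|a|\le3\mu$ and $|bs|\le|a|/s=O(\epsilon)$. Thus $A'=\pm I+O(\epsilon)$, which is (b) with $\sin2\pi\chi=0$ and $f_1=0$.

If $s=\sqrt{|a/b|}$ and $ab>0$, then $A_0'$ is symmetric. When $\|A_0'\|\ge1+C\epsilon$ with $C$ large, $A'$ preserves the cone of half-angle $\pi/4$ around the expanding direction of $A_0'$, which gives (a). Otherwise $A'=\pm I+O(\epsilon)$ again.

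If $s=\sqrt{|a/b|}$ and $ab<0$, then $A_0'=R_\chi$ with $|\sin2\pi\chi|=|a|/s\le2/s$. The remainder is $O(s\epsilon^2)$, which gives (b).
\end{proof}

\subsection{The normal form at Liouville scales}
An infinite set $\mathcal N\subset\mathbb N$ is a set of \emph{Liouville scales} if
\[
\liminf_{n\in\mathcal N}\frac{\ln q_{n+1}}{q_n}>\frac\ell2.
\]
Such a set exists exactly when $\ell<2\beta$. For $n\in\mathcal N$ put
\[
Q=q_{n+1},\qquad\hbar=q\alpha-p_n,\qquad\gamma=\lambda^{q/2}/q.
\]
By \eqref{cf}, there is $c>0$ such that for large $n\in\mathcal N$
\begin{equation}\label{liou}
\frac1{2Q}<|\hbar|<\frac1Q\le\lambda^{q/2},\qquad\gamma Q\ge Q^c.
\end{equation}
Near a gap edge the cocycle looks like a Mathieu equation with the small semiclassical parameter $\hbar/\gamma$. This picture is familiar from Helffer--Sj\"ostrand \cite{HS}. The difficulty is that the cosine term has size $\lambda^q$, which may be far smaller than the error $\hbar$ made by replacing $\alpha$ with $p_n/q_n$.

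\begin{proposition}\label{mathieu}
Fix $k\in\Z$ and a set $\mathcal N$ of Liouville scales. For $n\in\mathcal N$ let $E=E_n\in\Sigma$ satisfy $\|2\rho(E)-k\alpha\|_\T\le\gamma/20$. Along a subsequence there are real matrix functions $B$ with $|\det B|=1$ and $\|B\|_0^2\le e^{3\ell q/4}$, phases $\phi$, and a constant $v\ge-1$ independent of $n$, such that uniformly on $\R$
\begin{equation}\label{nf}
\pm A_E^B(\theta)=I+\gamma\mat01{V(\theta)}0+o(\gamma),\qquad V(\theta)=v+2\cos2\pi(q\theta+\phi).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: three modes.} Apply Proposition \ref{start} with $r=0.9\ell$ and $\delta=0.01\ell$, and let $m=k-\deg B=o(q)$. By \eqref{rot}, $\|2\xi-m\alpha\|_\T$ is negligible. Conjugating by the tame rotation $R_{m\theta/2}$ therefore gives a cocycle $\pm e^f$ with $|f|_r$ negligible. Now apply Lemma \ref{elim} with $\xi=0$. We obtain a conjugacy $B_1$ with
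\[
A_E^{B_1}=\pm e^g,\qquad\|B_1\|_r\le e^{0.02\ell q},\qquad|g|_r\text{ negligible}.
\]
The modes $0,\pm q$ are resonant, so by \eqref{apart} all other modes of $g$ have modulus at least $2q$. In real coordinates, and for real $\theta$,
\[
g(\theta)=X+Y(\theta)+O(e^{-2rq}),\qquad Y(\theta)=2\Re\big(\hat Ye(q\theta)\big),\qquad\|\hat Y\|\le e^{-rq},
\]
with $X$ constant and negligible. After a constant rotation, $X=\smat0ab0$ with $|a|\ge|b|$. Taking the real rotation number of the lift close to the identity, we have
\begin{equation}\label{small}
L(e^g)=0,\qquad|2\rho(e^g)|\le\gamma/20.
\end{equation}

We will twice use the following consequence of \eqref{small}.
\begin{enumerate}
\item[($*$)] No constant conjugation brings $g$, along a subsequence, to the form $\kappa\big(\smat01{\pm1}0+o(1)\big)$ with $\kappa\to0$ and $|\kappa|/\gamma\to\infty$.
\end{enumerate}
Indeed, the plus sign gives an expanding invariant cone, and the minus sign gives $|2\rho|\sim|\kappa|/\pi$.

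If $|ab|\ge e^{-rq}$ infinitely often, use a diagonal conjugation to give both entries of $X$ the modulus $|\kappa|=\sqrt{|ab|}$. The rest of $g$ becomes $O(|a|e^{-rq}/|\kappa|)=o(|\kappa|)$, contradicting ($*$). So for large $n$,
\begin{equation}\label{ab}
|ab|\le e^{-rq},\qquad|b|\le e^{-rq/2}.
\end{equation}

\emph{Step 2: the size of the cosine.} The $q$-th Fourier coefficient of $\tr A_E^{(q)}$ has modulus exactly $\lambda^q$. Let $\Pi=(e^g)^{(q)}$, which is bounded on the strip $r$. Since $B_1(\theta+q\alpha)=\pm B_1(\theta+\hbar)$, Cauchy's estimate gives, on the strip $0.8\ell$,
\[
\pm\tr A_E^{(q)}(\theta)=\tr\big(B_1(\theta)^{-1}B_1(\theta+\hbar)\Pi(\theta)\big)=\tr\Pi(\theta)+O(|\hbar|e^{0.04\ell q}).
\]
The $q$-th coefficient of the error is $O(|\hbar|e^{-0.76\ell q})=o(\lambda^q)$. Hence the $q$-th coefficient of $\tr\Pi$ has modulus $(1+o(1))\lambda^q$.

For real $\theta$ and $0\le j<q$ we have $Y(\theta+j\alpha)=Y(\theta)+O(q|\hbar|e^{-rq})$. Thus $\Pi=\exp(q(X+Y))+o(\lambda^q)$ on $\R$. By \eqref{ab},
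\[
-\det(X+Y(\theta))=ab+aY_{21}(\theta)+O(e^{-3rq/2})=O(e^{-rq}).
\]
Since $\tr e^Z=2\cosh\sqrt{-\det Z}$ for traceless $Z$, we get
\[
\tr\Pi(\theta)=2+q^2ab+q^2aY_{21}(\theta)+o(\lambda^q).
\]
Comparing $q$-th coefficients yields $a\hat Y_{21}=(1+o(1))\gamma^2e(\phi)$ for some $\phi$. In particular $|a|\ge\gamma^2e^{rq}/2\ge\gamma$ for large $n$.

\emph{Step 3: rescaling.} Let $B=B_1\operatorname{diag}(d_1,d_2)$, with $d_1/d_2=a/\gamma$ and $|d_1d_2|=1$. The bound on $B$ holds, \eqref{small} is unaffected, and $g$ becomes
\[
\gamma\mat01{v_n+2\cos2\pi(q\theta+\phi)}0+o(\gamma),\qquad v_n=ab/\gamma^2.
\]
If $|v_n|\to\infty$ along a subsequence, a further diagonal conjugation contradicts ($*$), with $\kappa=\gamma\sqrt{|v_n|}$. So we may assume $v_n\to v$, and \eqref{nf} follows.

Suppose $v<-1$. In one step of $e^g$ the polar angle $\vartheta$ of a vector changes by
\[
\gamma\big(V\cos^2\vartheta-\sin^2\vartheta\big)+o(\gamma).
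\]
This is $O(\gamma)$ everywhere, and negative in a fixed neighborhood of $\frac\pi2+\pi\Z$. So $\vartheta$ increases by at most $\pi$ over any interval of time. The phase $q\theta+\phi$ moves by $\hbar$ at each step. During the half of each of its turns in which the cosine is nonpositive, $\vartheta$ decreases by at least $(1-o(1))\gamma$ per step. The mean increment is therefore at most $-(\frac12-o(1))\gamma+\pi|\hbar|\le-\gamma/3$. This gives $|2\rho(e^g)|\ge\gamma/(3\pi)$, contrary to \eqref{small}.
\end{proof}

\section{Proof of Theorem \ref{thmA}}
We prove \eqref{heights} with $r_0<\ell$ in place of $r$. Fix $r\in(r_0,\ell)$ and let $\epsilon=e^{-rq/2}$.

Suppose the first inequality fails for infinitely many $n$, at labels $k=k_n$ with $|k|\ge q/2$. Choose $E$ in that gap with $L(E)=e^{-r_0q/2}$. By (F5), Proposition \ref{step} applies, and it gives $|m_1|\le r_0q/(2r)$. Case (b) would imply $L(E)=O(\epsilon)$, which is false. In case (a), \eqref{rot} shows that $k$ is the degree of the conjugacy. Then $|k|\le r_0q/(2r)+o(q)<q/2$, a contradiction.

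Suppose next that the second inequality fails infinitely often. Put $t=\min_{|j|\le4q}\|(k-j)\alpha\|_\T$, so that $h_kt>e^{-r_0q}$. The first inequality, with the exponent $r$, gives $h_k\le\epsilon$. Hence $\epsilon/t\to0$. Apply Proposition \ref{step} at the point $E$ of the gap where $L(E)=h_k$. By \eqref{rot} and the definition of $t$,
\[
\|2\rho(A')-jm\alpha\|_\T\ge t\q\qquad(j=0,\pm1).
\]
So we are in case (b), with $\|2\chi-jm\alpha\|_\T\ge t/2$ for $j=0,\pm1$, and $\|f_2\|_0=O(\epsilon^2/t)$.

In the coordinates of Section 3, split $f_1=f'+f''$ into its diagonal and off-diagonal parts. The equation $R_\chi^{-1}Y(\cdot+\alpha)R_\chi-Y=f''$ has a solution with $\|Y\|_0=O(\epsilon/t)$. Conjugating by $e^Y$ gives
\[
R_\chi e^{-Y-f''}e^{f_1+f_2}e^Y=R_\chi\big(I+f'+O(\epsilon^2/t)\big),
\]
because $e^{-Y-f''}=e^{-Y}(I-f''+O(\epsilon^2/t))$. Since $f'$ is skew-adjoint and $O(\epsilon)$, this cocycle has norm $1+O(\epsilon^2/t)$. Therefore $h_kt=O(e^{-rq})$, a contradiction. \qed

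\section{Proof of Theorem \ref{thmB}}
\subsection{The case $\ell>2\beta$}
For a gap $G$, let $x_G$ be the value of $\pi N$ on $G$ and let $h_G=\sup_GL$. Thus $h_G=\infty$ for the unbounded gaps.

\begin{lemma}\label{comb}
There are $\kappa\in(0,1)$ and $c_0>0$ such that $|x_G-x_{G'}|\ge c_0s^\kappa$ whenever $0<s\le1$ and $G\ne G'$ are gaps with $h_G,h_{G'}\ge s$.
\end{lemma}

\begin{proof}
Choose $r<\ell$ and $\kappa<1$ with $\kappa r/2>\beta$. If both gaps are unbounded, the distance is $\pi$. Otherwise their labels $k,k'$ differ, and we take $n$ with $q_n\le|k-k'|<q_{n+1}$. One of the labels has modulus at least $q_n/2$. So $s\le Ce^{-rq_n/2}$ by Theorem \ref{thmA}, where $C$ accounts for finitely many small $n$. By \eqref{sep},
\[
|x_G-x_{G'}|\ge\pi\|(k-k')\alpha\|_\T\ge\frac\pi{2q_{n+1}}\ge ce^{-\kappa rq_n/2}\ge c_0s^\kappa.\qedhere
\]
\end{proof}

Let $\omega(z,\cdot)$ be the harmonic measure of the upper half-plane $\C_+$ at $z$. The next lemma says that only one gap is visible from a point close to $\Sigma$.

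\begin{lemma}\label{onegap}
There are $c,C>0$ with the following property. For each $z\in\C_+$ with $L(z)\le1$, there is a gap such that the union of all other gaps has harmonic measure at most $CL(z)^c$ at $z$.
\end{lemma}

\begin{proof}
We use the Marchenko--Ostrovskii map \cite{MO}
\[
\Theta(z)=\pi+i\int\log(z-E)\,dN(E).
\]
It is holomorphic on $\C_+$, with $\Im\Theta=L>0$. On a gap $G$ it has boundary values $x_G+iL(E)$. Write $\Theta(z)=x+iy$, so that $y=L(z)$.

Recall that a positive harmonic function with boundary values at least $1$ on an open set $S\subset\R$ dominates $\omega(\cdot,S)$. Applied to $h_G\Im\big(1/(x_G-\Theta)\big)$, this gives, for bounded $G$,
\begin{equation}\label{near}
\omega(z,G)\le\frac{h_G\,y}{(x-x_G)^2+y^2}.
\end{equation}
Next, $2\omega(w,\R\setminus[x-R,x+R])\ge1$ when $w\in\C_+$ and $|w-x|\ge R$. Composing with $\Theta$ gives
\begin{equation}\label{far}
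\omega\Big(z,\bigcup_{|x_G-x|\ge R}G\Big)\le\frac{4y}{\pi R}.
\end{equation}

Fix $\sigma>0$ with $(1+\sigma)\kappa<1$, and put $s_0=y^{1+\sigma}$. By Lemma \ref{comb}, all gaps with $h_G\ge s_0$ except at most one satisfy $|x_G-x|\ge c_0s_0^\kappa/2$. By \eqref{far} they contribute $O(y^{1-(1+\sigma)\kappa})$.

For $s=2^{-j}s_0$ with $j\ge1$, the points $x_G$ with $s\le h_G<2s$ are $c_0s^\kappa$-separated. By \eqref{near} these gaps contribute $O\big(s(y^{-1}+s^{-\kappa})\big)$. The sum over $j$ is $O(y^\sigma+y^{1-\kappa})$.
\end{proof}

Let $y(t)=\max_{E\in\Sigma}L(E+it)$, which tends to $0$ with $t$ by (F1). Let $E\in\Sigma$ and $0<t\le1$. The Poisson kernel at $E+it$ is at least $1/(2\pi t)$ on $(E-t,E+t)$, and the exceptional gap lies on one side of $E$. So Lemma \ref{onegap} gives
\begin{equation}\label{hom}
|(E-t,E+t)\setminus\Sigma|\le(1+\delta(t))\,t,\qquad\delta(t)=Cy(t)^c.
\end{equation}
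This proves homogeneity.

Consider now the Herglotz function $F(z)=\int\frac{dN(E)}{E-z}=i\Theta'(z)$. At almost every $E\in\Sigma$, $\Theta'$ has a finite nonzero nontangential limit. This limit is positive, because $\Theta(E)$ is real and $\Im\Theta>0$ on $\C_+$. So $\xi=\frac1\pi\arg F(\cdot+i0)\in[0,1]$ equals $\frac12$ almost everywhere on $\Sigma$. For $E\in\Sigma$ and $0<t\le1$, the exponential representation of $F$ gives
\begin{align*}
\ln\frac{|F(E+it)|}{|F(E+i)|}
&=\int_\R\Big(\xi(E+s)-\frac12\Big)\Big(\frac s{s^2+t^2}-\frac s{s^2+1}\Big)ds\\
&\le C+\frac12\int_{t<|s|<1,\ E+s\notin\Sigma}\frac{ds}{|s|}
\ \le\ C+\frac12\int_t^1\frac{1+\delta(s)}s\,ds.
\end{align*}
The last step is an integration by parts, using \eqref{hom}.

As $|F(E+i)|\le1$ and $\delta(s)\to0$, we first get $|F(E+it)|\le Ct^{-2/3}$. Since $L(E+it)=\int_0^t\Im F(E+is)\,ds$, it follows that $y(t)\le Ct^{1/3}$. Then $\delta(s)/s$ is integrable, and the same inequality gives $|F(E+it)|\le Ct^{-1/2}$. Finally,
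\[
N(E+t)-N(E-t)\le2t\Im F(E+it)\le Ct^{1/2}\qquad(E\in\Sigma).
\]
Since $N$ is constant on gaps, this proves (i).

\subsection{The case $\ell<2\beta$}
Fix a set $\mathcal N$ of Liouville scales, keep the notation $Q,\hbar,\gamma$, and put $\eta=e^{-\gamma Q/100}$. Following Last--Shamis \cite{LS} and \cite{ALSZ}, we show that the spectrum is thin by bounding $L$ from below at complex energies.

\begin{lemma}\label{lower}
Fix $k\in\Z$. For all large $n\in\mathcal N$ the following holds. If $E\in\Sigma$ satisfies $\|2\rho(E)-k\alpha\|_\T\le\gamma/20$, and $E'$ is real with $|E'-E|\le\lambda^{2q}$, then $L(E'+i\eta)\ge\gamma/600$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of counterexamples, to which we apply Proposition \ref{mathieu}. Let $z=E'+i\eta$. Since $\|B\|_0^2|z-E|=o(\gamma)$, \eqref{nf} also holds for $A_z$, with a complex error term.

Fix $\theta$, and let $u\ne0$ be a solution of the eigenvalue equation at $z$ that is square summable at $+\infty$. Put
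\[
\vec u_j=(u(j),u(j-1))^T,\qquad w_j=B(\theta+j\alpha)^{-1}\vec u_j,\qquad S_j=\sum_{i\ge j}|u(i)|^2.
\]
Green's identity gives $\eta S_j=|\Im(u(j-1)\overline{u(j)})|$. Hence
\begin{equation}\label{green}
\eta S_j\le\|\vec u_j\|^2\le S_{j-1}.
\end{equation}
Let $\mathfrak q_j=\Re(w_{j,1}\overline{w_{j,2}})$. If $\|q(\theta+j\alpha)+\phi\|_\T\le\frac1{10}$, then $V(\theta+j\alpha)\ge0.6$, and \eqref{nf} gives
\begin{equation}\label{form}
\mathfrak q_{j+1}-\mathfrak q_j=\gamma\big(V|w_{j,1}|^2+|w_{j,2}|^2\big)+o(\gamma)\|w_j\|^2\ge\frac\gamma2\|w_j\|^2\ge\gamma|\mathfrak q_j|.
\end{equation}

Let $T=\lfloor Q/20\rfloor$ and $i\in\Z$. By \eqref{liou} there is $j\in[i+T+1,i+3Q]$ with $\|q(\theta+j\alpha)+\phi\|_\T\le|\hbar|$. Then \eqref{form} holds at all times in $[j-T,j+T]$. At time $j$ it shows that either $\mathfrak q_{j+1}\ge\frac\gamma4\|w_j\|^2$ or $\mathfrak q_j\le-\frac\gamma4\|w_j\|^2$. In the first case $|\mathfrak q|$ grows by a factor at least $1+\gamma$ at each forward step, and in the second case at each backward step. Consequently
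\[
\|w_j\|^2\le C\gamma^{-1}e^{-\gamma T/2}\max\big(\|w_{j-T}\|^2,\|w_{j+T}\|^2\big).
\]
Combine this with \eqref{green}, the bound on $B$, and $q=o(\gamma Q)$. We obtain
\[
S_{i+3Q}\le S_j\le\eta^{-1}e^{Cq-\gamma T/2}S_i\le e^{-\gamma Q/100}S_i.
\]
So $\|\vec u_j\|$ decays at a rate at least $\gamma/600$, for every $\theta$. As $\|A_z^{(j)}(\theta)\|\ge\|\vec u_0\|/\|\vec u_j\|$, we get $L(z)\ge\gamma/600$, a contradiction.
\end{proof}

By (F1), the function $L(E+i\eta)-L(E)$ is nonnegative and has integral $\pi\eta$ over $\R$. Therefore, for large $n\in\mathcal N$,
\begin{equation}\label{cheb}
\big|\{E\in\R:\ L(E)<\gamma/1200,\ L(E+i\eta)\ge\gamma/600\}\big|\le\frac{1200\pi\eta}\gamma\le e^{-\gamma Q/200}.
\end{equation}

\begin{lemma}\label{cover}
Let $E_*$ be an endpoint of a gap. For all large $n\in\mathcal N$, the set
\[
Z=\{E\in\R:\ |E-E_*|\le\lambda^{2q},\ L(E)<\gamma/1200\}\supset\Sigma\cap[E_*-\lambda^{2q},E_*+\lambda^{2q}]
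\]
is a union of at most $2Q$ intervals, of total length at most $e^{-\gamma Q/200}$.
\end{lemma}

\begin{proof}
The bound on the length follows from Lemma \ref{lower} and \eqref{cheb}. By Theorem \ref{thmA} at the next scale $n+1$, gaps with label $|k|\ge Q/2$ have height at most $e^{-\ell Q/4}<\gamma/1200$. So $\{L\ge\gamma/1200\}$ meets at most $Q+2$ gaps. By concavity it meets each of them in an interval.
\end{proof}

By \eqref{liou}, $e^{-\gamma Q/200}$ is smaller than any power of $1/Q$, while $\lambda^{2q}\ge Q^{-4}$. Hence $\Sigma$ has lower density zero at $E_*$.

Let $I$ be the component of $Z$ that contains $E_*$. At both of its endpoints $L=\gamma/1200$. They therefore lie in two distinct gaps with labels of modulus less than $Q/2$. By \eqref{sep}, $N$ increases by at least $1/(2Q)$ on $I$, although $|I|\le e^{-\gamma Q/200}$. So $N$ satisfies no H\"older condition at $E_*$, and (ii) is proved. \qed

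\section{Proof of Theorem \ref{thmC}}
Suppose first that $\beta<r<\ell$. Write $q=q_n$ and $Q=q_{n+1}$. For fixed $j$, the points $(k-j)\alpha$ with $|k|<Q/2$ are $1/(2Q)$-separated on the circle. At most two of them have $\|(k-j)\alpha\|_\T<1/(2Q)$. Over the others, the sum of $\|(k-j)\alpha\|_\T^{-1}$ is $O(Q\ln Q)$. Summing over $|j|\le4q$ and using both parts of \eqref{heights}, we get for large $n$
\[
\sum_{q/2\le|k|<Q/2}h_k\le Cq\big(e^{-rq/2}+e^{-rq}Q\ln Q\big).
\]
This is summable in $n$, so $\sum h_k<\infty$.

Suppose now that $\ell<\beta$. We use the classical relation between critical values and entropy, in the form
\begin{equation}\label{entropy}
\int N'(E)\ln N'(E)\,dE\le\sum_kh_k.
\end{equation}
To prove it, let $\Sigma_m$ be the convex hull of $\Sigma$ with the first $m$ bounded gaps removed. Its capacity $\mathcal C_m$ is at least $1$, and its Green function $g_m$ is at most $L$. By \cite[Chapter 5]{S}, its equilibrium density is
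\[
w_m(E)=\frac1\pi\prod_{j=1}^m|E-c_j|\prod_{i=1}^{2m+2}|E-E_i|^{-1/2},
\]
where the $E_i$ are the endpoints of the bands and there is one $c_j$ in each removed gap. Since $\int\ln|E-t|\,w_m(E)\,dE=g_m(t)+\ln\mathcal C_m$,
\[
\int w_m\ln(\pi w_m)\,dE=\sum_jg_m(c_j)-\ln\mathcal C_m\le\sum_kh_k.
\]
As $\Sigma_m$ decreases to $\Sigma$, the measures $w_m\,dE$ converge weakly to $dN$. Lower semicontinuity of the entropy gives \eqref{entropy}.

Choose Liouville scales with $\liminf\ln Q/q>\ell$, so that $\gamma^2Q\to\infty$. The set $S=\{E\in\Sigma:N(E)\le\gamma/20\}$ has $dN$-measure $\gamma/20$. By Lemma \ref{lower} with $k=0$ and \eqref{cheb}, $|S|\le e^{-\gamma Q/200}$. Use Jensen's inequality on $S$, and $t\ln t\ge-1$ on $\Sigma\setminus S$. This gives
\[
\int N'\ln N'\,dE\ge\frac\gamma{20}\Big(\ln\frac\gamma{20}+\frac{\gamma Q}{200}\Big)-|\Sigma|.
\]
The right side tends to infinity, so $\sum h_k=\infty$ by \eqref{entropy}. \qed

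\section{Proof of Theorem \ref{thmD}}
Write $\Sigma_j=\Sigma_{\lambda_j,\alpha_j}$, so that $K=\Sigma_1+\dots+\Sigma_d$. If $\lambda_j>1$, the preceding results apply to $\Sigma_j$ after a dilation.

\subsection{Finitely many gaps}
\begin{lemma}\label{thick}
If $\ell>2\beta$, there is $t_0>0$ such that, for $0<t\le t_0$, any two distinct gaps of $\Sigma$ of length at least $t$ are at distance at least $2t$.
\end{lemma}

\begin{proof}
Suppose their distance is less than $2t$, and let $E$ be the endpoint of one gap that faces the other. Each gap contains an interval of length $t$ within $[E-3t,E+3t]$. So each has harmonic measure at least $1/(10\pi)$ at $E+it$. For small $t$ this contradicts Lemma \ref{onegap}.
\end{proof}

Assume that the hypothesis of (i) holds for $j=1,2$, and take $t_0$ that works for both $\Sigma_1$ and $\Sigma_2$. Cut these sets at all gaps of length at least $t_0$. This leaves finitely many pieces, whose bounded gaps are shorter than $t_0$. By Lemma \ref{thick}, every piece has diameter at least $2t_0$ and thickness at least $2$. By Theorem \ref{gaplemma}, the sum of a piece of $\Sigma_1$ and a piece of $\Sigma_2$ is an interval, of length at least $4t_0$. Hence the compact set $K$ is a union of intervals of length at least $4t_0$, and has finitely many components. This proves (i).

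\subsection{Cantorvals}
We show that $K$ is a Cantorval when all $\lambda_j\ne1$ and the following condition holds.
\begin{enumerate}
\item[(L)] There is a sequence $q\to\infty$ of common denominators of convergents of $\alpha_1,\dots,\alpha_d$, whose successors $Q_1,\dots,Q_d$ satisfy $Q_i\le Q_j^3$ and $\liminf q^{-1}\ln Q_j>\frac12|\ln\lambda_j|$ for all $i,j$.
\end{enumerate}

First, $K$ is the closure of its interior. Let $x=\sum E_j$ with $E_j\in\Sigma_j$. By (F2), every neighborhood of $E_j$ meets $\Sigma_j$ in a set of positive measure. By Steinhaus' theorem, the sum of two sets of positive measure contains an interval. So there are interior points of $K$ arbitrarily close to $x$.

Next, let $x\in K$ and $\delta>0$ satisfy $(x-\delta,x)\cap K=\emptyset$. We must show that $K$ contains no interval $[x,x+t]$ with $t>0$. The argument for left endpoints of gaps is symmetric. Let
\[
\mathcal A=\Big\{(a_1,\dots,a_d)\in\prod_j\Sigma_j:\ \sum_ja_j=x\Big\}.
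\]
For $a\in\mathcal A$, each $(a_j-\delta,a_j)$ is disjoint from $\Sigma_j$. So $a_j$ is the right endpoint of a gap of length at least $\delta$, and $\mathcal A$ is finite.

By compactness, if $t$ is small and $\sum E_j\in[x,x+t]$ with $E_j\in\Sigma_j$, then $\max_j|E_j-a_j|<\delta$ for some $a\in\mathcal A$. Then $E_j\ge a_j$ for all $j$, and consequently $E_j\le a_j+t$. Thus
\[
K\cap[x,x+t]\subset\bigcup_{a\in\mathcal A}\ \sum_{j=1}^d\big(\Sigma_j\cap[a_j,a_j+t]\big).
\]
Take $t=Q^{-5}$, where $Q=\max_jQ_j$, along the sequence in (L). By Lemma \ref{cover} and \eqref{liou}, each set $\Sigma_j\cap[a_j,a_j+t]$ is covered by $2Q$ intervals of length at most $e^{-Q^c}$, for some $c>0$ and all large $q$. Therefore
\[
|K\cap[x,x+t]|\le\#\mathcal A\cdot(2Q)^d\,d\,e^{-Q^c}=o(t).
\]
So $K$ is a Cantorval. Under the hypotheses of (ii), condition (L) holds with $Q_1=\dots=Q_d$, and (ii) follows.

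For (iii), let $U_M$ be the set of vectors in $\R^d$ for which there are a prime $q\ge M$, integers $p_j$ not divisible by $q$, and a number $s\ge M$ with
\[
e^{-2sq}<|q\alpha_j-p_j|<e^{-sq}\qquad(1\le j\le d).
\]
Each $U_M$ is open and dense. So the vectors in $\bigcap_MU_M$ with irrational coordinates form a dense $G_\delta$. For such a vector and large $M$, each $p_j/q$ is a convergent of $\alpha_j$ by Legendre's criterion, and $\frac12e^{sq}<Q_j<e^{2sq}$ by \eqref{cf}. Hence (L) holds for all couplings, which proves (iii). \qed

\appendix
\section{Proof of Lemma \ref{interp}}
The function $\varphi(t)=\ln\max(|1-e(t)|,1/q)$ has variation $2\ln(2q)$ and mean $O(1/q)$ on the circle. By the Denjoy--Koksma inequality,
\[
q^{-C}\le\prod_{i=0}^{q-1}\max(|z-z_i|,1/q)\le q^C\qquad(|z|=1).
\]
Let $w_j(z)=\prod_{i\ne j}(z-z_i)$. By \eqref{sep}, $|z_i-z_j|>2/q$ for $i\ne j$. So, with a larger $C$, we have $|w_j|\le q^C$ on the circle and $|w_j(z_j)|\ge q^{-C}$. From $w_j'/w_j=\sum_{i\ne j}(z-z_i)^{-1}$ it follows that the derivatives of $w_j^{-M}$ of order less than $M$ at $z_j$ are bounded by a power of $q$ depending only on $M$.

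Let $T_j$ be the Taylor polynomial of degree $M-1$ of $Pw_j^{-M}$ at $z_j$. Then $P=\sum_jw_j^MT_j$, since both sides have degree less than $Mq$ and their difference vanishes to order $M$ at every $z_j$. The lemma follows. \qed

\begin{thebibliography}{99}
\bibitem{Ast} S. Astels, Cantor sets and numbers with restricted partial quotients, Trans. Amer. Math. Soc. 352 (2000).
\bibitem{A1} A. Avila, The absolutely continuous spectrum of the almost Mathieu operator, arXiv:0810.2965.
\bibitem{A2} A. Avila, Global theory of one-frequency Schr\"odinger operators, Acta Math. 215 (2015).
\bibitem{AD} A. Avila, D. Damanik, Absolute continuity of the integrated density of states for the almost Mathieu operator with non-critical coupling, Invent. Math. 172 (2008).
\bibitem{AJ} A. Avila, S. Jitomirskaya, Almost localization and almost reducibility, J. Eur. Math. Soc. 12 (2010).
\bibitem{ALSZ} A. Avila, Y. Last, M. Shamis, Q. Zhou, On the abominable properties of the almost Mathieu operator with well-approximated frequencies, Duke Math. J. 173 (2024).
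\bibitem{AYZ} A. Avila, J. You, Q. Zhou, Sharp phase transitions for the almost Mathieu operator, Duke Math. J. 166 (2017).
\bibitem{AMS} J. Avron, P. van Mouche, B. Simon, On the measure of the spectrum for the almost Mathieu operator, Comm. Math. Phys. 132 (1990).
\bibitem{BJ} J. Bourgain, S. Jitomirskaya, Continuity of the Lyapunov exponent for quasiperiodic operators with analytic potential, J. Stat. Phys. 108 (2002).
\bibitem{CCYZ} A. Cai, C. Chavaudret, J. You, Q. Zhou, Sharp H\"older continuity of the Lyapunov exponent of finitely differentiable quasi-periodic cocycles, Math. Z. 291 (2019).
\bibitem{DF} D. Damanik, J. Fillman, One-Dimensional Ergodic Schr\"odinger Operators, I and II, Graduate Studies in Mathematics, Amer. Math. Soc.
\bibitem{DFG} D. Damanik, J. Fillman, A. Gorodetski, Multidimensional Schr\"odinger operators whose spectrum features a half-line and a Cantor set, arXiv:2001.03875.
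\bibitem{DGSV} D. Damanik, M. Goldstein, W. Schlag, M. Voda, Homogeneity of the spectrum for quasi-periodic Schr\"odinger operators, J. Eur. Math. Soc. 20 (2018).
\bibitem{E} L. H. Eliasson, Floquet solutions for the 1-dimensional quasi-periodic Schr\"odinger equation, Comm. Math. Phys. 146 (1992).
\bibitem{HZ} R. Han, S. Zhang, Large deviation estimates and H\"older regularity of the Lyapunov exponents for quasi-periodic Schr\"odinger cocycles, Int. Math. Res. Not. (2022).
\bibitem{HLQZ} B. Helffer, Q. Liu, Y. Qu, Q. Zhou, Cantor spectrum for multidimensional quasi-periodic Schr\"odinger operators, arXiv:2506.03577.
\bibitem{HS} B. Helffer, J. Sj\"ostrand, Analyse semi-classique pour l'\'equation de Harper II, M\'em. Soc. Math. France 40 (1990).
\bibitem{HY} X. Hou, J. You, Almost reducibility and non-perturbative reducibility of quasi-periodic linear systems, Invent. Math. 190 (2012).
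\bibitem{J} S. Jitomirskaya, Metal-insulator transition for the almost Mathieu operator, Ann. of Math. 150 (1999).
\bibitem{JM} R. Johnson, J. Moser, The rotation number for almost periodic potentials, Comm. Math. Phys. 84 (1982).
\bibitem{LS} Y. Last, M. Shamis, Zero Hausdorff dimension spectrum for the almost Mathieu operator, Comm. Math. Phys. 348 (2016).
\bibitem{LYZZ} M. Leguil, J. You, Z. Zhao, Q. Zhou, Asymptotics of spectral gaps of quasi-periodic Schr\"odinger operators, arXiv:1712.04700.
\bibitem{Li} X. Li, Quantitative reducibility of Gevrey quasi-periodic cocycles and its applications, arXiv:2112.07251.
\bibitem{LiuShi} W. Liu, Y. Shi, Upper bounds on the spectral gaps of quasi-periodic Schr\"odinger operators with Liouville frequencies, J. Spectr. Theory 9 (2019).
\bibitem{LiuYuan} W. Liu, X. Yuan, H\"older continuity of the spectral measures for one-dimensional Schr\"odinger operator in exponential regime, J. Math. Phys. 56 (2015).
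\bibitem{MO} V. A. Marchenko, I. V. Ostrovskii, A characterization of the spectrum of Hill's operator, Mat. Sb. 97 (1975).
\bibitem{MeO} P. Mendes, F. Oliveira, On the topological structure of the arithmetic sum of two Cantor sets, Nonlinearity 7 (1994).
\bibitem{N} S. Newhouse, The abundance of wild hyperbolic sets and non-smooth stable sets for diffeomorphisms, Publ. Math. IH\'ES 50 (1979).
\bibitem{S} B. Simon, Szeg\H{o}'s Theorem and Its Descendants, Princeton University Press, 2011.
\bibitem{T} A. Takase, On the spectra of separable 2D almost Mathieu operators, arXiv:2012.11827.
\end{thebibliography}
\end{document}
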